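\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\supp}{supp}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\dd{\mathrm{d}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\title{Bramson's correction for FKPP fronts\\ under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $u$ solve the FKPP equation $\partial_tu=\Delta u+u-u^2$ on a complete
manifold with nonnegative Ricci curvature, or in a smooth convex domain with
Neumann boundary condition. No symmetry is assumed. We show that Bramson's
formula $2t-\frac32\log t$ locates the front on every such space, provided
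that position is measured by the Green distance
$b=-\log\big[(1-\Delta)^{-1}u_0\big]$. The initial condition $u_0$ may be
compactly supported or, for instance, the indicator of any union of unit balls.

Our main result gives the position up to $o(1)$. The remaining shift is
bounded, and for compactly supported data it extends continuously to the
Martin boundary. The solution converges to the critical travelling wave
outside a set of asymptotic density zero. This extends the theorems of Bramson,
G\"artner and Roquejoffre--Rossi--Roussier-Michon to spaces in which the
linearised equation cannot be solved. The proof applies the Li--Yau inequality
from both ends of a Brownian bridge.
\end{abstract}

\section{Introduction}

The Fisher--Kolmogorov--Petrovsky--Piscounov (FKPP) equation
\begin{equation}\label{FKPP}
\partial_tu=\Delta u+u-u^2
\end{equation}
describes the invasion of an unstable state by a stable one. On the real line,
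with a step initial condition, Bramson \cite{Bra83} proved that the solution
approaches the slowest travelling wave, placed at $m(t)+a$, where $a$ is a
constant and
\begin{equation}\label{defm}
m(t)=2t-\frac32\log t .
\end{equation}
The linearised equation $\partial_th=\Delta h+h$ predicts the right speed, but
its level sets are delayed by only $\frac12\log t$.

Much of the later work asks how universal \eqref{defm} is, and how it can be
read from a linear problem. Ebert and van Saarloos \cite{EvS00} argued that the
logarithm, and a further term $-3\sqrt{\pi/t}$, are produced by the leading edge
of the front. Berestycki, Brunet, Harris and Roberts \cite{BBHR17} obtained both
terms for the linearised equation with an absorbing boundary, by writing the
solution as an expectation over a bridge. For \eqref{FKPP} itself, the vanishing
corrections were proved in \cite{NRR19,Gra19}.

Here we study universality with respect to the space in which the front moves.
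In $\R^n$, with compactly supported data, G\"artner \cite{Gar82} located the
front at distance $2t-\frac{n+2}2\log t+\cO(1)$; see also \cite{Duc15}.
Roquejoffre, Rossi and Roussier-Michon \cite{RRR19} showed that the $\cO(1)$
converges to a function of the direction. There are related results for periodic
media \cite{HNRR16,Sha19}, lattices \cite{Hu26} and hyperbolic space
\cite{MPT15,GGQ26}, and Hamel and Rossi \cite{HR23} estimate the logarithmic lag
for some unbounded initial supports in $\R^n$. In all these works the space has a
large symmetry group, which supplies exponential solutions of the linearised
equation and precise heat kernel asymptotics. For domains without symmetry,
the theory of Berestycki, Hamel and Nadirashvili \cite{BHN10} concerns the
speed, that is, the position up to $o(t)$.

We show that a curvature bound can replace symmetry, down to precision $o(1)$.
Under nonnegative Ricci curvature the front lies where the solution of the
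linearised equation is of order~$t$. In terms of Riemannian distance the
resulting delay depends on the geometry. In terms of the Green distance it is
always given by \eqref{defm}.

Several ideas are borrowed. The Feynman--Kac representation over bridges and the
use of barrier estimates are Bramson's. Zlato\v{s} \cite{Zla12} composed wave
profiles with solutions of the linearised equation in order to build fronts in
heterogeneous media. The Fisher information bound \eqref{fisher} is a form of an
estimate of Clerc, Conforti and Gentil \cite[Theorem~4.9]{CCG20} for entropic
interpolations, and the weight in \eqref{nuprime} is that of the derivative
martingale of Lalley and Sellke \cite{LS87}. The new step is to show that the
logarithm of the linear solution, evaluated along a bridge, is a one-dimensional
Brownian bridge up to errors which are only logarithmic on each scale.

\section{Statement of the problem and main results}

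Throughout, $M$ is either a complete connected $n$-dimensional Riemannian
manifold with $\mathrm{Ric}\ge0$, or the closure of a smooth convex domain of
$\R^n$. In the second case all equations carry the Neumann condition. We study
\begin{equation}\label{eq}
\partial_tu=\Delta u+u-u\,g(u),\qquad u(0,\cdot)=u_0 .
\end{equation}
The function $g:[0,1]\to[0,1]$ is continuous and strictly increasing, $g(1)=1$,
$g(u)\le Cu^\gamma$ for some $\gamma>0$, and $ug(u)$ is $C^1$. We write $U$ for
the critical travelling wave on the line, which decreases from $1$ to $0$ and is
normalised by
\[
U''+2U'+U-Ug(U)=0,\qquad U(z)\sim ze^{-z}\quad\text{as }z\to+\infty .
\]

The initial condition $u_0:M\to[0,1]$ is measurable and not almost everywhere
zero. We assume that it is \emph{thick}: there are $\rho_0,c_0>0$ such that the
average of $u_0$ over the ball $B(y,\rho_0)$ is at least $c_0$ for every
$y\in\supp u_0$. Every compactly supported $u_0$ is thick, and so is the indicator
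of any union of unit balls.

\medskip\noindent We use the following notation.
\begin{itemize}
\item $d$ is the distance on $M$, and $V(x,\rho)$ is the volume of $B(x,\rho)$.
\item $P_t=e^{t\Delta}$ has kernel $p_t$, and
$G=(1-\Delta)^{-1}=\int_0^\infty e^{-t}P_t\,\dd t$ has kernel $G(x,y)$.
\item $b=-\log Gu_0$ is the \emph{Green distance} from the initial condition.
\item $y^\pm=\max(\pm y,0)$, and $c,C$ are positive constants that may change from
line to line.
\end{itemize}

Our first theorem locates the front up to a bounded error.

\begin{thm}\label{thm1}
For each $\eps>0$ there is $C$, depending only on $\eps,n,g,\rho_0,c_0$, such that
for $t\ge C$,
\[
u(t,x)\ge1-\eps\ \text{ if }\ b(x)\le m(t)-C,\qquad
u(t,x)\le\eps\ \text{ if }\ b(x)\ge m(t)+C .
\]
\end{thm}

\noindent\textbf{Remarks.}
\begin{itemize}
\item The constant does not depend on $M$ except through its dimension. We need no
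upper curvature bound, no lower bound on volumes, and nothing on the structure of
$M$ at infinity.
\item For $g(u)=u$ and $u_0=\one_A$, $u(t,x)$ is the probability that a branching
Brownian motion started at $x$ has a particle in $A$ at time $t$. This probability
passes from near $0$ to near $1$ at time
$\frac12b(x)+\frac34\log b(x)+\cO(1)$.
\end{itemize}

Our main result replaces the bounded error by $o(1)$.

\begin{thm}\label{thm2}
There is a bounded function $a:M\to\R$ such that, with
\[
\xi(t,x)=b(x)-2t+\frac32\log t-a(x),
\]
the following statements hold.

\smallskip\noindent(a) The leading edge is that of the critical wave, everywhere
along the front:
\[
\lim_{L\to\infty}\ \limsup_{t\to\infty}\ \sup_{x:\,L\le\xi(t,x)\le2L}\
\Big|\frac{u(t,x)}{U(\xi(t,x))}-1\Big|=0 .
\]

\noindent(b) If $t_j\to\infty$ and $|\nabla b(x_j)|\to1$, then
$u(t_j,x_j)-U\big(\xi(t_j,x_j)\big)\to0$. The condition on $\nabla b$ holds outside a
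set of asymptotic density zero, in the sense that for every $L\ge1$,
\begin{equation}\label{density}
\limsup_{b(x)\to\infty}\ \frac1{V(x,L)}\int_{B(x,L)}\big|1-|\nabla b|^2\big|
\le\frac{C(n)}L .
\end{equation}

\noindent(c) For each $\eps>0$ there is a bounded function $\nu\ge0$, supported
within a bounded distance of $\supp u_0$, such that
\[
\limsup_{b(x)\to\infty}\ \Big|a(x)-\log\frac{G\nu(x)}{Gu_0(x)}\Big|\le\eps .
\]
\end{thm}

Part (a) determines $a(x)$ up to $o(1)$ as $b(x)\to\infty$. Part (c) says that,
apart from the logarithm, the effect of the nonlinearity on the position amounts
to a change of the source in a linear problem. We give two consequences for a
noncompact $M$, a point $o\in M$ and a compactly supported $u_0$.

\begin{corr}\label{cor1}
One can write $\xi(t,x)=-\log G(o,x)-m(t)-a_o(x)$, where $a_o(x)$ converges as $x$
tends to any point of the Martin boundary of $1-\Delta$. The limit is a continuous
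function on that boundary.
\end{corr}

Indeed, by (c), $a_o$ is a uniform limit at infinity of functions
$\log\int\frac{G(y,x)}{G(o,x)}\nu(y)\,\dd y$ with $\nu$ compactly supported. These
extend continuously to the Martin boundary by its definition.

\begin{corr}\label{cor2}
If the manifold $M$ is rotationally symmetric about $o$, and $\Sigma(\rho)$ is the
area of the sphere of radius $\rho$, then the front lies at
\[
d(o,x)=2t-\frac32\log t-\frac12\log\Sigma(t)+\cO(1).
\]
In particular, every logarithmic coefficient in $[\frac32,\frac{n+2}2]$ occurs.
\end{corr}

To see this, note that $H=\Sigma'/\Sigma$ is nonincreasing and
$0\le H\le(n-1)/\rho$. The function $y(\rho)=\sqrt{\Sigma}\,G(o,\cdot)$ solves
$y''=(1+\frac12H'+\frac14H^2)y$, and $\frac12H'+\frac14H^2$ is integrable at
infinity. Hence $y\sim ce^{-\rho}$, and Theorem~\ref{thm1} applies.

\medskip\noindent\textbf{Remarks.}
\begin{itemize}
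\item In $\R^n$ with compactly supported data, $b=|x|+\frac{n-1}2\log|x|+\cO(1)$,
$|\nabla b|\to1$, and the Martin boundary is the sphere. We recover the uniform
convergence of \cite{RRR19}.
\item The gradient of $b$ can stay away from $1$ in norm where fronts meet. If $u_0$ is
the indicator of the complement of a quadrant in $\R^2$, then
$|\nabla b|^2\to\frac12$ along the diagonal. We do not determine the spaces in which
$|\nabla b|\to1$ for all compactly supported data, and we do not study the term of
order $t^{-1/2}$.
\end{itemize}

\section{Writing the solution as an expectation over a bridge}

We use the following classical facts, in which constants depend only on $n$. First,
$P_t1=1$, $V(x,2\rho)\le2^nV(x,\rho)$, and
\begin{equation}\label{gauss}
\frac{c\,e^{-d(x,y)^2/(3t)}}{V(y,\sqrt t)}\le p_t(x,y)\le
\frac{C\,e^{-d(x,y)^2/(5t)}}{V(y,\sqrt t)},
\qquad\text{so that}\quad\int p_t(x,y)\,e^{d(x,y)^2/(6t)}\,\dd y\le C .
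\end{equation}
The upper bound also holds for $t|\partial_tp_t|$. Second, for a positive measure
$\nu$ we have the Li--Yau inequality
\begin{equation}\label{LY}
\Delta\log P_t\nu\ge-\frac n{2t}.
\end{equation}
It passes from the heat kernel to $P_t\nu$ because
$v\mapsto v\Delta\log v=\Delta v-|\nabla v|^2/v$ is superadditive, and it implies that
$t^{n/2}P_t\nu$ is nondecreasing in $t$. Third, for bounded $w$ (Lipschitz in the
first inequality),
\begin{equation}\label{BE}
|\nabla P_tw|\le P_t|\nabla w|,\qquad|\nabla P_tw|^2\le\frac{P_t(w^2)}{2t}.
\end{equation}
For manifolds see \cite{LY86,BGL14}. Convex domains are $\mathrm{RCD}^*(0,n)$
spaces, for which see \cite{EKS15,Jia15,JLZ16,Sav14}.

For $\ell\ge1$, call a nonzero positive measure $\nu$ \emph{$\ell$-thick} if
\begin{equation}\label{thick}
e^{-\ell-d(x,\supp\nu)^2}\le P_1\nu(x)\le e^\ell\qquad\text{for all }x\in M .
\end{equation}
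By \eqref{gauss} and volume doubling, $u_0$ is $\ell$-thick with
$\ell=\ell(n,\rho_0,c_0)$. So are a point mass $V(y,1)$ at $y$ and the indicator of a
union of unit balls, with $\ell=\ell(n)$.

Fix an $\ell$-thick $\nu$. We define the following functions of
$(\tau,y)\in(0,\infty)\times M$:
\[
v=P_\tau\nu,\qquad h=e^\tau v,\qquad\alpha=\log v,\qquad
\lambda=\partial_\tau\alpha=\Delta\alpha+|\nabla\alpha|^2,
\]
\begin{equation}\label{defz}
z=\log\frac\tau h=\log\tau-\tau-\alpha,\qquad
D=1+\frac z\tau-|\nabla\alpha|^2,\qquad R=|D|+\frac1\tau .
\end{equation}
Thus $h$ solves the linearised equation. The function $z$ will play the role of the
distance to the front, and $R$ will control all the errors.

Given $(t,x)$, choose $y$ with law $p_t(x,y)\nu(\dd y)/v(t,x)$ and let
$(X_s)_{0\le s\le t}$ be the bridge from $x$ to $y$ of the Brownian motion with
generator $\Delta$. We call its law $\P=\P_{t,x}$. Up to a time $s<t$, it has density
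$v(t-s,X_s)/v(t,x)$ with respect to Brownian motion. Along the bridge we write
\[
\tau=t-s,\qquad F_s=F(t-s,X_s).
\]
In estimates of expectations, a function with no subscript is evaluated at the
starting point $(t,x)$. The process $(\tau,X_s)$ is Markov, with generator
$\cL=-\partial_\tau+\Delta+2\nabla\alpha\cdot\nabla$. Direct computation gives
\begin{equation}\label{gen}
\cL\alpha=|\nabla\alpha|^2,\qquad\cL z=D-\frac{z+1}\tau,\qquad
|\nabla z|^2=1+\frac z\tau-D,\qquad\Big|\cL\frac z\tau\Big|\le\frac R\tau .
\end{equation}
Consequently, if $\psi'$, $(1+|z|)\psi''$ and $\psi-z\psi'$ are bounded on $\R$, then
\begin{equation}\label{genpsi}
\cL\frac{\psi(z)}\tau=\frac1\tau\Big[\psi''+D(\psi'-\psi'')
+\frac{\psi-z\psi'-\psi'+z\psi''}\tau\Big]=\frac{\psi''(z)}\tau+\cO\Big(\frac R\tau\Big).
\end{equation}

If $w$ solves the equation in \eqref{eq}, then $\cL(w/h)=g(w)\,w/h$. The Feynman--Kac
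formula reads
\begin{equation}\label{FK}
\frac wh(t,x)=\E\Big[e^{-\int_0^sg(w_q)\,\dd q}\,\Big(\frac wh\Big)_s\Big].
\end{equation}
Now take $\psi(z)=e^zU(z)$. It satisfies $\psi''=g(U)\psi$, which decays exponentially
at both ends, so \eqref{genpsi} applies and $\psi(z)=z+\cO(1)$ for $z\ge0$. Since
$U(z)/h=\psi(z)/\tau$, we obtain
\begin{equation}\label{approx}
\cL\frac{U(z)}h=g\big(U(z)\big)\frac{U(z)}h+\cO\Big(\frac R\tau\Big).
\end{equation}
Thus $U(z)$ is an approximate solution of \eqref{eq}, and our task is to estimate $R$
along the bridge.

A word on integrability. By \eqref{gauss}, \eqref{LY} and \eqref{thick}, the functions
$v$, $v\log v$, $\partial_\tau v$ and $|\nabla v|^2/v$ are bounded when $\tau$ is bounded away from
zero. So $\alpha_s$, $\lambda_s$ and $|\nabla\alpha|_s^2$ are integrable, and the
stochastic integrals below are martingales. In a convex domain, It\^o's formula is
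applied only to functions satisfying the Neumann condition, so no boundary terms appear.

\section{The Li--Yau toolbox}

In this section constants depend only on $n$, unless stated otherwise. The Li--Yau
inequality bounds $\Delta\alpha$ from below. Applied from the other end of the bridge,
it also bounds the mean of $\Delta\alpha$ from above. Put
$\beta(s,y)=\log p_s(x,y)$; along the bridge, $\beta$ and its derivatives are evaluated
at $(s,X_s)$.

\begin{lem}\label{twosided}
For $0<s<t$ we have $\E[\lambda_s]=\E[\partial_s\beta]=\lambda$, and
\begin{gather}
\E\big[|\nabla\alpha+\nabla\beta|_s^2\big]\le\frac n{2s}+\frac n{2\tau},\label{fisher}\\
-\frac n{2\tau}\le\E\big[(\Delta\alpha)_s\big]\le\min\Big(\frac n{2s},\Delta\alpha\Big).
\label{lap}
\end{gather}
\end{lem}

\begin{proof}
The density of $X_s$ is $p_s(x,\cdot)\,v(\tau,\cdot)/v(t,x)$. By the semigroup property
and integration by parts,
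\[
\int p_s\,\partial_\tau v=\int v\,\partial_sp_s=-\int\nabla p_s\cdot\nabla v
=\partial_tv(t,x).
\]
That is, $\E[\lambda_s]=\E[\partial_s\beta]=-\E[(\nabla\alpha\cdot\nabla\beta)_s]=\lambda$.
Since $|\nabla\alpha|^2=\lambda-\Delta\alpha$ and
$|\nabla\beta|^2=\partial_s\beta-\Delta\beta$, we get
\[
0\le\E\big[|\nabla\alpha+\nabla\beta|_s^2\big]=-\E[(\Delta\alpha)_s]-\E[\Delta\beta].
\]
By \eqref{LY}, $\Delta\alpha\ge-n/(2\tau)$ and $\Delta\beta\ge-n/(2s)$. This proves everything
except the bound by $\Delta\alpha(t,x)$. For that, Cauchy--Schwarz and \eqref{BE} give
\[
\E\big[|\nabla\alpha|_s^2\big]=\frac{P_s(|\nabla v|^2/v)}{P_sv}
\ge\frac{(P_s|\nabla v|)^2}{(P_sv)^2}\ge|\nabla\alpha(t,x)|^2,
\]
where $v=v(\tau,\cdot)$, and we subtract both sides from $\lambda$.
\end{proof}

Put $\Lambda=\lambda+n+1$ and $\delta=(\Delta\alpha)^+$. At times at least $1$,
\eqref{LY} shows that $\Lambda$ dominates each of $1$, $|\lambda|$, $|\nabla\alpha|^2$
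and $\delta$. Moreover $\E[\Lambda_s]=\Lambda$.

\begin{lem}\label{timeder}
For $t\ge2$,
\begin{equation}\label{tlambda}
|t\lambda+\alpha|\le C(\ell+\log t+\Lambda).
\end{equation}
There is $t_0=t_0(n)\ge16$ such that, for $t\ge\max(t_0,\ell)$,
\begin{equation}\label{Lambda}
|\nabla z|^2\le\Lambda\le C\Big(1+\frac{z^+}t\Big),\qquad
-C\Lambda\le\partial_tz\le-\frac12 .
\end{equation}
Finally, if $\tau=t-s\ge2$, then
\begin{equation}\label{defect}
\E[R_s]\le\min\Big(\frac n{2s},\delta\Big)+C\,\frac{\ell+\log\tau+\Lambda}\tau .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{gen} and Lemma~\ref{twosided},
\begin{equation}\label{entropy}
\E[\alpha_s]-\alpha=\int_0^s\E\big[|\nabla\alpha|_q^2\big]\dd q
=s\lambda-\int_0^s\E[(\Delta\alpha)_q]\,\dd q .
\end{equation}
For $s=t-1$, the right side is $t\lambda+\cO(\Lambda+\log t)$ by \eqref{lap}. Since
$X_t\in\supp\nu$, \eqref{thick} gives
$|\alpha_{t-1}|\le\ell+d(X_{t-1},X_t)^2$. So \eqref{tlambda} will follow from
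\begin{equation}\label{laststep}
\E\big[d(X_{t-1},X_t)^2\big]\le C\Lambda .
\end{equation}
Given $X_t=y$, the law of $X_{t-1}$ has density $p_{t-1}(x,\cdot)/p_t(x,y)$ with respect
to $p_1(y,\cdot)$. Apply \eqref{entropy} with $s=1$ to the reversed bridge, from $y$ to
$x$. It shows that the relative entropy of this law is at most
$\partial_t\log p_t(x,y)+n/2$, whose average over $y$ is $\lambda+n/2$. The entropy
inequality and \eqref{gauss} now give
$\frac16\E[d(X_{t-1},X_t)^2]\le\lambda+n/2+C$, which is \eqref{laststep}.

As $-\alpha\le t+z^+$, \eqref{tlambda} gives $t\Lambda\le Ct+z^++C\Lambda$ when
$t\ge\ell$. For $t$ large this is the first part of \eqref{Lambda}. The second part follows from
$\partial_tz=1/t-1-\lambda$ and $\lambda\ge-n/(2t)$.

For \eqref{defect}, write $D=\Delta\alpha+(\log\tau-\alpha-\tau\lambda)/\tau$. The
first term is handled by \eqref{lap}, since $|\Delta\alpha|\le\Delta\alpha+n/\tau$.
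The second is handled by \eqref{tlambda} at time $\tau$, since $\E[\Lambda_s]=\Lambda$.
\end{proof}

We can now show that $z_s$ is close to a one-dimensional Brownian bridge.

\begin{lem}\label{invariance}
Let constants depend also on $\ell$. If $t\ge\max(t_0,\ell)$ and $z=z(t,x)\le t$, then for
$s\le t-2$,
\[
z_s=\frac\tau t\,z+\mathcal N_s+\mathcal R_s,\qquad\E[\mathcal N_s^2]\le C\tau,\qquad
\E\Big[\sup_{s\le t-2}|\mathcal R_s|\Big]\le C\log^2t .
\]
If $t\to\infty$ and $z/t\to0$, with $x$ and the $\ell$-thick measure $\nu$ allowed to
vary, then $(\mathcal N_{\sigma t}/\sqrt t)_{0\le\sigma\le1}$ converges in law, for the
uniform norm, to $\sqrt2$ times a standard Brownian bridge.
\end{lem}

\begin{proof}
Let $N$ be the martingale part of $z_s$, stopped at $t-2$. Its bracket is
$2\int|\nabla\alpha|^2_q\,\dd q$, and $\E[|\nabla\alpha|_q^2]\le\Lambda\le C$. It\^o's
formula for $z/\tau$ and \eqref{gen} give the decomposition, with
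\[
\mathcal N_s=\tau\int_0^s\frac{\dd N_q}{t-q}=N_s-\tau\int_0^s\frac{N_q\,\dd q}{(t-q)^2},
\qquad|\mathcal R_s|\le\int_0^{t-2}R_q\,\dd q .
\]
The two moment bounds follow from the It\^o isometry and \eqref{defect}. Since
$|\nabla\alpha|^2-1=z/\tau-D$, they imply
\[
\E\int_0^{t-2}\big||\nabla\alpha|_q^2-1\big|\,\dd q\le|z|+C\sqrt t .
\]
If $z/t\to0$, the martingale central limit theorem shows that $N_{\sigma t}/\sqrt t$
converges to $\sqrt2$ times a Brownian motion. The linear map $N\mapsto\mathcal N$ has
norm at most $2$ and sends Brownian motion to the Brownian bridge.
\end{proof}

The last tool converts $z$ into a Green distance. Its proof, by Laplace's method, is in
the appendix.

\begin{lem}\label{green}
Suppose that $\nu$ is a bounded $\ell$-thick function, and put
$\hat z(t,x)=-\log G\nu(x)-m(t)+\frac12\log\pi$. As $t\to\infty$,
\[
\sup_{x\in M}\big|\arctan z(t,x)-\arctan\hat z(t,x)\big|\to0,
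\]
at a rate depending only on $n$, $\ell$ and $\sup\nu$. Moreover, for each $L$, uniformly
on $\{|z|\le L\}$,
\[
\lambda\to1\qquad\text{and}\qquad\nabla\alpha-\nabla\log G\nu\to0 .
\]
\end{lem}

\section{Survival of the bridge and proof of Theorem~\ref{thm1}}

Define
\[
\eps(T)=\frac{\ell+\log T}{\sqrt T},\qquad
\omega(t,x)=\Big(\frac{\delta+t^{-1}\log t}{1+z^+}\Big)^{1/4}.
\]
By \eqref{Lambda}, $\omega\le C(1+z^+)^{-1/4}$ when $t$ is large and $z\le t$. Both theorems rest on the
following stability estimate, which is uniform in time.

\begin{prop}\label{stab}
Let $\nu$ be $\ell$-thick. Let $w$ solve the equation in \eqref{eq} for $t\ge T$, with
values in $[0,1]$. Let $\tilde w$ be either $U(z)$ or another such solution, and suppose
that $g(\tilde w)\ge k>0$ on $\{t\ge T,\ z\le0\}$. There are $\eps_0>0$ and $C$, depending only on
$n,g,k$, with the following property.

Suppose that $\eps(T)\le\eps_0$, $3\le K\le\sqrt T$, $A\ge1$, and that for one choice of
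sign,
\begin{equation}\label{stabhyp}
\pm(w-\tilde w)\le Ae^{-z}\Big(\frac{\sqrt T}K+z\,\one_{\{z\ge K\sqrt T\}}\Big)
\qquad\text{at time }T .
\end{equation}
Then, with the same sign, for $t\ge\max(8T,e^\ell)$ and $z\le t/\sqrt T$,
\begin{equation}\label{stabconc}
\pm(w-\tilde w)\le CA\,(1+z^+)e^{-z}\Big(\omega+\eps(T)+\frac1K\Big).
\end{equation}
\end{prop}

When $\tilde w=U(z)$, we can take $k=g(U(0))$. We first deduce Theorem~\ref{thm1}, and
then prove the proposition.

\subsection{Proof of Theorem~\ref{thm1}}

Take $\nu=u_0$, and let constants depend on $n,g,\rho_0,c_0$. We show that, for all
large $t$,
\begin{equation}\label{twosidedu}
u\le C(1+z^+)e^{-z}\ \text{ on }M,\qquad u\ge c\,(1+z^+)e^{-z^+}\ \text{ where }z\le ct,
\end{equation}
and that $u\to1$ uniformly as $t\to\infty$ and $z\to-\infty$. Theorem~\ref{thm1} then
follows from Lemma~\ref{green}.

Fix $K$ large, and then $T$ large. At time $T$ we have $u\le h=Te^{-z}$, so
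\eqref{stabhyp} holds for $u-U(z)$ with $A=K\sqrt T$. This gives the upper bound where
$z\le t/\sqrt T$. Elsewhere we simply use $u\le h=te^{-z}$.

For the lower bound, let $w$ be the solution equal to $\min(1,h)$ at time $T$. At that
time $U(z)\le w$ wherever $z\le K\sqrt T$, if $T$ is large enough. So \eqref{stabhyp}
holds for $U(z)-w$ with $A$ depending only on $g$. With $K$ and $T$ chosen accordingly,
there are $L_1$ and $t_1$ such that $w\ge\frac12U(z)$ when $t\ge t_1$ and
$L_1\le z\le t/\sqrt T$. Now $e^{-T}w$ is a subsolution, and
$u(T,\cdot)\ge P_Tu_0\ge e^{-T}w(T,\cdot)$. Hence $u\ge e^{-T}w$, which is the lower
bound for $z\ge L_1$.

It remains to look behind the front. By \eqref{Lambda}, $z$ differs from $z(t,x)$ by at most a constant
$C_1$ on $B(x,1)$ whenever $z(t,x)\le t$. Put $L_2=L_1+C_1$, and enlarge $t_1$ so that
$L_2+C_1\le t_1/\sqrt T$. Suppose that $t\ge t_1$ and $z(t,x)\le L_2$, and let $t'$ be the first
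time in $[t_1,t]$ at which $z(t',x)\le L_2$. Then $u(t',\cdot)\ge c$ on $B(x,1)$. If
$t'>t_1$ this is the bound just proved, and if $t'=t_1$ it follows from
$u\ge v=t_1e^{-t_1-z}$.

Let $\underline u(s,\rho)$ be the radial solution in $\R^n$ with initial value
$c\one_{\{\rho<1\}}$. It is nonincreasing in $\rho$, and $\underline u(s,0)$ is positive
and tends to $1$ \cite{AW78}. By the Laplacian comparison theorem,
$\Delta d(x,\cdot)\le(n-1)/d(x,\cdot)$ weakly; in a convex domain the outer normal
derivative of $d(x,\cdot)$ is also nonnegative. So $\underline u(s,d(x,\cdot))$ is a weak
subsolution on $M$, and
\[
u(t,x)\ge\underline u(t-t',0).
\]
This completes \eqref{twosidedu}. By \eqref{Lambda},
$t-t'\ge\min\big(t-t_1,\,c(L_2-z(t,x))\big)$, so it also gives the convergence to $1$.
\qed

\subsection{Proof of Proposition~\ref{stab}}

We kill the bridge at rate $k$ when it is behind the front, and so set
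\[
\kappa_s=\exp\Big(-k\int_0^s\one_{\{z_q\le0\}}\,\dd q\Big).
\]
Let $\phi$ solve $\phi''=k_0\phi$ with $\phi(z)=e^{\sqrt kz}$ for $z\le-1$, where $k_0$ is
smooth and $k\one_{\{z\le-1\}}\le k_0\le k\one_{\{z\le0\}}$. Then $\phi$ is positive and increasing,
and it is affine on $[0,\infty)$. By \eqref{genpsi},
\begin{equation}\label{super}
\big(\cL-k\one_{\{z\le0\}}\big)\frac{\phi(z)}\tau\le C\,\frac R\tau .
\end{equation}

We begin with a ballot estimate which may lose a logarithm.

\begin{lem}\label{ballot}
Let $t\ge\max(t_0,\ell)$, $x\in M$ and $1\le S\le7t/8$. Put
$Q=1+z^++\log S+(\ell+\log t)S/t$. Then
\[
\E[\kappa_Sz_S^+]\le CQ\qquad\text{and}\qquad\E[\kappa_S]\le CQ/\sqrt S .
\]
\end{lem}

\begin{proof}
By \eqref{Lambda} and \eqref{defect}, $\E\int_0^SR_s\,\dd s\le CQ$. Let
$\Psi=t\phi(z)/\tau$, which lies between $\phi(z)$ and $8\phi(z)$ for $s\le S$. From
\eqref{super} we get $\E[\kappa_s\Psi_s]\le CQ$ for $s\le S$. This proves the first bound.

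Let $L=\sqrt S$ and $\Theta(y)=L(1-e^{-y/L})$, so that $y\Theta'(y)\le\Theta(y)\le y$. Where
$0\le z\le L$, we have $\Theta''(\Psi)\le-c/L$ and, by \eqref{gen},
$|\nabla\Psi|^2\ge c(1-R)$. Therefore
\[
\big(\cL-k\one_{\{z\le0\}}\big)\Theta(\Psi)\le CR-\frac cL\one_{\{0\le z\le L\}},
\qquad\text{and}\qquad
\E\int_0^S\kappa_s\one_{\{0\le z_s\le L\}}\,\dd s\le CLQ .
\]
We also have $\int_0^S\kappa_s\one_{\{z_s\le0\}}\dd s\le1/k$ and
$\E[\kappa_s;z_s>L]\le CQ/L$. As $\kappa$ is nonincreasing,
$S\,\E[\kappa_S]\le C(1+LQ+SQ/L)$, which is the second bound.
\end{proof}

Iterating this over dyadic scales removes the loss.

\begin{lem}\label{survival}
Let $T,K,t,x$ be as in Proposition~\ref{stab}, and put $\mu=(1+z^+)/t$. Then
\begin{gather}
I:=\E\int_0^{t-T}\kappa_s\frac{R_s}{t-s}\,\dd s\le C\mu\big(\omega+\eps(T)\big),
\qquad\E[\kappa_{t-T}]\le C\mu\sqrt T,\label{surv1}\\
\E\Big[\kappa_{t-T}\frac{z_{t-T}}T\,;\ z_{t-T}\ge K\sqrt T\Big]
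\le C\mu\big(\omega+\eps(T)+K^{-2}\big).\label{surv2}
\end{gather}
\end{lem}

\begin{proof}
If $\eps_0$ is small, then $T\ge\max(t_0,\ell)$ and $\eps(\cdot)$ decreases on
$[T,\infty)$. At the starting point we have $\Lambda\le C$ and $\ell\le\log t$.

First consider $s\le7t/8$. By \eqref{defect},
$\E[R_s]\le C(\delta+t^{-1}\log t)\le C$. For $s\ge2$ we can instead apply \eqref{defect}
from time $s/2$, by the Markov property. With \eqref{Lambda} and Lemma~\ref{ballot} this gives
\[
\E[\kappa_sR_s]\le C\,\E\Big[\kappa_{s/2}\Big(\frac1s+\frac{\log t}t+\frac{z_{s/2}^+}{t^2}\Big)\Big]
\le C\,\frac{\log s}s\cdot\frac{1+z^++\log s}{\sqrt s}\le C\,\frac{1+z^+}{s^{4/3}} .
\]
The final bound is trivially true for $s\le2$ as well. The integral over $(0,\infty)$ of the smaller
of our two bounds is $\cO\big((1+z^+)\omega\big)$. Hence these times contribute at most
$C\mu\omega$ to $I$.

For the remaining times, put $J=\mu+I$, which is finite, and
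$\Pi(\tau)=\E[\kappa_{t-\tau}]$. By \eqref{super},
\begin{equation}\label{firstmoment}
\E[\kappa_{t-\tau}z_{t-\tau}^+]\le C\tau J\qquad\text{for }T\le\tau\le t .
\end{equation}
For $T\le\tau\le t/2$, apply Lemma~\ref{ballot} with $S=\tau$ from time $t-2\tau$. We get
\[
\Pi(\tau)\le C\sqrt\tau\,J+C\eps(\tau)\,\Pi(2\tau).
\]
For $t/8\le\tau\le t/4$, two applications of this and $\Pi\le1$ give
$\Pi(\tau)\le C\sqrt t\,J+Ct^{-1}\log^2t$, which is at most $C\sqrt\tau J$ because
$J\ge1/t$. If $\eps_0$ is small, induction over dyadic intervals extends this to
\begin{equation}\label{Pi}
\Pi(\tau)\le C\sqrt\tau\,J\qquad\text{for }T\le\tau\le t/4 .
\end{equation}
For $T\le\tau\le t/8$, apply \eqref{defect} from time $t-2\tau$. With \eqref{Lambda},
\eqref{firstmoment} and \eqref{Pi}, it yields
\[
\E[\kappa_{t-\tau}R_{t-\tau}]\le\frac C\tau\big((\ell+\log\tau)\Pi(2\tau)+J\big)
\le C\eps(\tau)J .
\]
Since $\int_T^\infty\eps(\tau)\,\dd\tau/\tau\le C\eps(T)$, we conclude that
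$I\le C\mu\omega+C\eps(T)(\mu+I)$. For small $\eps_0$ this gives the bound on $I$, and
also $J\le C\mu$. Then \eqref{Pi} completes \eqref{surv1}.

For \eqref{surv2}, let $\zeta=z/\tau$ and $\zeta_*=K/(3\sqrt T)$, so that
$\zeta\le\zeta_*$ at the starting point. Choose a convex $C^2$ function $\varphi$ which
vanishes on $(-\infty,\zeta_*]$, has slope $1$ on $[2\zeta_*,\infty)$, and satisfies
$\varphi''\le2/\zeta_*$. Since $1/T\le\zeta_*\le1/3$, \eqref{gen} gives
\[
\cL\varphi(\zeta)\le C\frac R\tau+\frac{C\zeta^+}{\zeta_*^2\tau^2}\qquad\text{for }\tau\ge T .
\]
By \eqref{firstmoment}, $\E[\kappa_{t-T}\varphi(\zeta_{t-T})]\le CI+C\mu/K^2$. We conclude
because $\varphi(\zeta)\ge\zeta/3$ for $\zeta\ge3\zeta_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
Let $W=\pm(w-\tilde w)/h$. By \eqref{approx}, $\cL W=\Gamma W+\cO(R/\tau)$, where
\[
\Gamma=\frac{wg(w)-\tilde wg(\tilde w)}{w-\tilde w}
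=g(\tilde w)+w\,\frac{g(w)-g(\tilde w)}{w-\tilde w},
\]
and $\Gamma=g(\tilde w)$ where $w=\tilde w$. The function $\Gamma$ is bounded and at least
$k\one_{\{z\le0\}}$, and $hW$ is bounded. The Feynman--Kac formula gives
\[
W(t,x)\le\E[\kappa_{t-T}W_{t-T}^+]+CI .
\]
By \eqref{stabhyp},
$W^+\le A\big(\frac1{K\sqrt T}+\frac zT\one_{\{z\ge K\sqrt T\}}\big)$ at time $T$. We apply
Lemma~\ref{survival} and multiply by $h=te^{-z}$.
\end{proof}

\section{Restarting the linear equation, and proof of Theorem~\ref{thm2}}

The proof of Theorem~\ref{thm1} lost a constant factor at time $T$. To avoid this, we
run the nonlinear equation up to a large time $r$ and use the result to build a better
source $\nu'$. Unprimed quantities are those attached to $u_0$, and primed ones are those
attached to $\nu'$. \emph{When unprimed quantities are evaluated at time $t$, primed ones
are evaluated at time $t-r$.} Constants $c,C$ depend on $n,g,\rho_0,c_0$, while $c_K,C_K$
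may also depend on $K$ and $r$.

\begin{prop}\label{restart}
For every large $K$, and every $r$ large enough in terms of $K$, there is a bounded
$\ell'$-thick function $\nu'$, with $\ell'=2K^2\sqrt r$, which is supported within a bounded
distance of $\supp u_0$ and satisfies
\begin{equation}\label{sandwich}
c_Ku_0\le\nu'\le C_KP_ru_0 .
\end{equation}
Moreover, put $T=K^6r$ and $Z=\{x:\sqrt T/K\le z(r+T,x)\le2K\sqrt T\}$. At time $t=r+T$,
\begin{align}
&|u-U(z')|\le Ce^{-z'}\sqrt T/K&&\text{on }Z,\label{onZ}\\
&z'\le C\sqrt T/K\quad\text{or}\quad z'\ge K\sqrt T&&\text{outside }Z.\label{offZ}
\end{align}
\end{prop}

We prove this in Section~\ref{secrestart}. First we show how it implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm2}]
For each large integer $K$, fix $r$ as in Proposition~\ref{restart}, so large that
$\eps(r+T)$ and $\eps'(T)$ are at most $3/K$. Let $w$ be the solution equal to $u\one_Z$ at
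time $r+T$.

We apply Proposition~\ref{stab} twice. By \eqref{twosidedu} it applies to $u-w$, with
source $u_0$, $\tilde w=u$ and initial time $r+T$. By \eqref{onZ} and \eqref{offZ} it
applies with both signs to $w-U(z')$, with source $\nu'$ and initial time $T$. In both cases
$A\le C$. For large $t$ and $z,z'\le\sqrt t$ we obtain
\begin{equation}\label{twoest}
\begin{aligned}
0\le u-w&\le C(1+z^+)e^{-z}\big(\omega+K^{-1}\big),\\
|w-U(z')|&\le C(1+z'^+)e^{-z'}\big(\omega'+K^{-1}\big).
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Construction of the shift.} Define
\[
a_K=\log\frac{G\nu'}{Gu_0}-2r-\frac12\log\pi,\qquad\xi_K=b-m(t)-a_K .
\]
By \eqref{sandwich} and $GP_ru_0\le e^rGu_0$, the function $a_K$ is bounded. By
Lemma~\ref{green}, when $\xi_K$ stays bounded and $t\to\infty$,
\begin{equation}\label{zxi}
z'=\xi_K+o(1),\qquad z=\xi_K+a_K+\tfrac12\log\pi+o(1).
\end{equation}

We need a bound on $a_K$ that does not depend on $K$. Let $L_0$ be a large constant. Given $x$
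with $b(x)$ large, choose $t$ such that $\min(\xi_K,\xi_K+a_K)=L_0$. Then
$\omega,\omega'\le CL_0^{-1/4}$. By \eqref{twosidedu} and \eqref{twoest}, $w(t,x)$ is comparable
both to $ze^{-z}$ and to $z'e^{-z'}$, with constants independent of $K$. Hence
$|z-z'|\le C$, that is,
\[
\limsup_{b(x)\to\infty}|a_K(x)|\le C .
\]
We can now add the two lines of \eqref{twoest}. Uniformly for bounded $\xi_K$, as
$t\to\infty$,
\begin{equation}\label{final}
|u-U(\xi_K)|\le C(1+\xi_K^+)e^{-\xi_K}\big(\omega+\omega'+K^{-1}\big)+o(1),
\qquad\omega+\omega'\le\frac C{(1+\xi_K^+)^{1/4}} .
\end{equation}

Use \eqref{final} for two values $K\le K_1$, at the time when $\xi_K=L$. It shows that
$U(\xi_K)/U(\xi_{K_1})=1+\cO(L^{-1/4}+K^{-1})+o(1)$. Since $(\log U)'\to-1$ at $+\infty$,
letting $L\to\infty$ gives
\[
\limsup_{b(x)\to\infty}|a_K-a_{K_1}|\le C/K .
\]
Choose levels $b_K$ increasing to infinity fast enough. Set $a=a_K$ on
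$\{b_K\le b<b_{K+1}\}$ for each large $K$, and $a=0$ on the rest of $M$. Then $a$ is bounded
and $\limsup_{b(x)\to\infty}|a-a_K|\le C/K$ for every large $K$. This is (c), with
$\nu=\pi^{-1/2}e^{-2r}\nu'$. Letting $t\to\infty$ and then $K\to\infty$ in \eqref{final}
proves (a).

\smallskip\noindent\emph{Convergence to the wave.} Let $(t_j,x_j)$ be as in (b). If
$\xi\to\pm\infty$ along a subsequence, the conclusion there follows from Theorem~\ref{thm1}. So
suppose that $\xi$ is bounded, and fix $K$. By Lemma~\ref{green},
\begin{equation}\label{deltab}
\Delta\alpha=\lambda-|\nabla\alpha|^2=1-|\nabla b|^2+o(1),
\end{equation}
so $\omega\to0$. By \eqref{sandwich}, with $C_K$ enlarged if necessary, $C_Kv-v'$ is a positive solution of the heat equation
from time $r$ on. Superadditivity of $v\Delta\log v$ and \eqref{LY} then give
\[
v'\Delta\alpha'\le C_K\,v\Big(\Delta\alpha+\frac n{2(t-r)}\Big).
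\]
The ratio $v/v'$ is bounded by \eqref{zxi}, so $\omega'\to0$ too. We let $j\to\infty$ and
then $K\to\infty$ in \eqref{final}.

Finally we prove \eqref{density}. Every point with $b$ large has $z=0$ at some large time,
so \eqref{deltab} and \eqref{LY} give $|\nabla b|\le1+o(1)$ as $b\to\infty$. Since $b$ is
bounded on $\supp u_0$, the ball $B(x,2L)$ avoids this support when $b(x)$ is large, and
on that ball $\Delta b=|\nabla b|^2-1$. Let $\chi$ be a $1/L$-Lipschitz cutoff equal to $1$
on $B(x,L)$ and to $0$ outside $B(x,2L)$. Then
\[
\int\chi\,(1-|\nabla b|^2)=\int\nabla\chi\cdot\nabla b\le\frac2LV(x,2L).
\]
The negative part of $1-|\nabla b|^2$ is $o(1)$, and volume doubling gives
\eqref{density}.
\end{proof}

\subsection{Proof of Proposition~\ref{restart}}\label{secrestart}

Let $E$ be the union of the unit balls centred at the points where
$z(r,\cdot)\le K^2\sqrt r$, and define
\begin{equation}\label{nuprime}
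\nu'=\big(1+z^+(r,\cdot)\big)\,u(r,\cdot)\,\one_E .
\end{equation}
On $E$ we have $z(r,\cdot)\le K^2\sqrt r+C$ by \eqref{Lambda}. So \eqref{twosidedu} gives
$e^{-K^2\sqrt r-C}\le\nu'\le C$ on $E$, and $\nu'$ is $\ell'$-thick for large $r$. The set
$E$ contains $\supp u_0$, on which $v(r,\cdot)\ge r^{-n/2}e^{-\ell}$. It lies within a
bounded distance of $\supp u_0$ by \eqref{gauss}. Together with $u\le h$, these facts give
\eqref{sandwich}.

From now on $t=r+T$, $K$ is fixed and $r\to\infty$. We work under the bridge $\P_{t,x}$
attached to $u_0$, so that $z_T=z(r,X_T)$. Put
\[
\theta=\frac z{\sqrt T},\qquad Y=\frac{z_T}{\sqrt r},\qquad
F=\sqrt r\,\frac uh(r,X_T),\qquad\varrho=\frac{h'(T,x)}{h(t,x)} .
\]
By \eqref{twosidedu}, $F\le C(Y^++r^{-1/2})$, and $F\ge cY^+$ when $X_T\in E$. From the
definitions,
\begin{equation}\label{ratio}
\varrho=\E\Big[\frac{\nu'(X_T)}{h(r,X_T)}\Big]=\E\big[(r^{-1/2}+Y^+)F\,;\,X_T\in E\big],
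\qquad z'=z-\log\varrho+\cO(1).
\end{equation}

\subsubsection*{Points outside $Z$}

By \eqref{ratio} we always have $\varrho\le CK^4$. So $z>2K\sqrt T$ implies
$z'\ge K\sqrt T$ for large $r$.

Suppose instead that $z<\sqrt T/K$. By Lemma~\ref{invariance}, with probability at least
$\frac12$ we have $|z_T-rz/t|\le C\sqrt r$. On this event $X_T\in E$, since $K$ is large,
and \eqref{twosidedu} gives
\[
\frac{\nu'(X_T)}{h(r,X_T)}\ge\frac cr\,e^{-z_T^-}\ge e^{-z^--C\sqrt r}.
\]
Hence $z'\le z^++C\sqrt r\le C\sqrt T/K$. This proves \eqref{offZ}.

\subsubsection*{Points of $Z$}

It is enough to prove \eqref{onZ} along an arbitrary sequence $r\to\infty$, $x\in Z$, for
which $\theta$ converges in $[1/K,2K]$. By Lemma~\ref{invariance}, $Y$ is uniformly
integrable and converges in law to a Gaussian variable $\mathcal Y$ with mean in $[0,1]$
and variance in $[1,2]$. As $Y\le K^2+1$ when $X_T\in E$, \eqref{ratio} gives
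$c\le\varrho\le C$ for large $r$. Therefore $z'=z+\cO(1)$.

The main point is that the probability of surviving until time $T$ depends on the
endpoint $X_T$ only through the number $Y$.

\begin{lem}\label{decouple}
Along the sequence,
\[
\E\Big[e^{-\int_0^Tg(u_s)\,\dd s}\,\Big|\,X_T\Big]-\big(1-e^{-\theta Y^+/K^3}\big)\to0
\qquad\text{in probability}.
\]
\end{lem}

Assume this for the moment. By \eqref{FK} and the uniform integrability of $F$,
\[
\sqrt T\,\frac uh(t,x)=\E\big[K^3(1-e^{-\theta Y^+/K^3})F\big]+o(1).
\]
We compare the right side with $\theta\varrho$, using \eqref{ratio}. When $X_T\in E$, the
integrands differ by at most $C\theta^2K^{-3}(Y^+)^3+o(1)$, and $Y\le K^2+1$. When
$X_T\notin E$, they differ by at most $CY\min(\theta Y,K^3)$, and $Y\ge K^2$. Both bounds
are uniformly integrable, so
\[
\limsup\Big|\sqrt T\,\frac uh-\theta\varrho\Big|
\le\frac CK\,\E\big[|\mathcal Y|^3\big]+CK\,\E\big[\mathcal Y^2;\mathcal Y\ge K^2\big]\le\frac CK .
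\]
Since $h\varrho=h'=Te^{-z'}$, this says that $u=e^{-z'}\big(z+\cO(\sqrt T/K)\big)$. On the other
hand $U(z')=e^{-z'}\big(z+\cO(1)\big)$, and \eqref{onZ} follows. It remains to prove the
lemma.

\begin{proof}[Proof of Lemma~\ref{decouple}]
Given $X_T=y$, the path $(X_s)_{s\le T}$ is the Brownian bridge from $x$ to $y$. This is the
law $\P_{T,x}$ attached to the point mass $V(y,1)$ at $y$, which is $\ell(n)$-thick. We mark
the quantities attached to this source with a superscript $y$; along the path they are
evaluated at $(T-s,X_s)$. Below, $y=X_T$.

Under the conditional law, It\^o's formula shows that $\alpha_s-\alpha_s^y$ has drift
$-|\nabla\alpha-\nabla\alpha^y|_s^2$ and bracket $2\int|\nabla\alpha-\nabla\alpha^y|_s^2\,\dd s$.
The function $\beta$ of Lemma~\ref{twosided} is the same for both sources. Applying
\eqref{fisher} to each, and averaging over $y$, we get
\[
\E\big[|\nabla\alpha-\nabla\alpha^y|_s^2\big]\le\frac{2n}s+\frac{2n}{T-s}.
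\]
Lemma~\ref{twosided} also gives $\E[\lambda^y(T,x)]=\lambda\le C$, so the left side is bounded
for $s\le1$. Its integral over $[0,T-2]$ is therefore $\cO(\log T)$. By Doob's inequality and
\eqref{defz}, the oscillation of $z_s-z_s^y$ on $[0,T-2]$ has mean $\cO(\log T)$.

At $s=T-2$, \eqref{tlambda} gives $\E[|z^y_{T-2}|]\le C\,\E[\Lambda^y_{T-2}]\le C$. By
Lemma~\ref{invariance}, $z_s-z_T=o(\sqrt T)$ in probability, uniformly on $[T-2,T]$. Hence
\[
\sup_{s\le T-2}\big|z_s-z_T-z_s^y\big|=o(\sqrt T)\qquad\text{in probability}.
\]
In particular $z^y(T,x)=z-z_T+o(\sqrt T)$. So Lemma~\ref{invariance} applies to $z_s^y$ under
the conditional law, for $y$ outside a set of vanishing probability. It follows that,
conditionally on $X_T$, the path $(z_{\sigma T}/\sqrt T)_{0\le\sigma\le1}$ is asymptotically a
Brownian bridge of variance $2$ from $\theta$ to $Y/K^3$.

Almost surely such a bridge either has a positive minimum or spends a positive time below
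zero. The first case has probability $1-e^{-\theta Y^+/K^3}$. In that case
$\int_0^Tg(u_s)\,\dd s\to0$, by the upper bound in \eqref{twosidedu} and
$g(u)\le Cu^\gamma$. In the second case the integral tends to infinity, by the lower bound in
\eqref{twosidedu}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{green}]
Constants depend on $n$, $\ell$, $\sup\nu$ and $L$. Suppose first that $|z(t,x)|\le L$, so that
$\alpha(t,x)=-t+\cO(\log t)$. We drop $x$ from the notation. By \eqref{tlambda} and
\eqref{Lambda}, $\lambda\to1$, and the function $f(\sigma)=\sigma\alpha(\sigma)$ satisfies
$|f'|\le C(\log t+|f|/t^2)$ on $[t/20,3t]$. By Gronwall's lemma, on this interval
$\Lambda\le C$ and
\begin{equation}\label{scale}
\alpha(\sigma)=\frac t\sigma\,\alpha(t)+\cO\Big(|\sigma-t|\frac{\log t}t\Big).
\end{equation}
Consequently
\[
e^{-\sigma}v(\sigma)=e^{-t}v(t)\exp\Big(-\frac{(\sigma-t)^2}\sigma
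+\cO\Big(|\sigma-t|\frac{\log t}t\Big)\Big).
\]
The integral of this over $[t/20,3t]$ is $(1+o(1))\sqrt{\pi t}\,e^{-t}v(t)=e^{-2t+\cO(\log t)}$,
and it is concentrated on $|\sigma-t|\le t^{2/3}$.

The other times are negligible. For $1/3\le\sigma\le t/20$, monotonicity of
$\sigma^{n/2}v$ and \eqref{scale} give $v(\sigma)\le e^{-19t}$. Then \eqref{thick} gives
$d(x,\supp\nu)^2\ge18t$, so \eqref{gauss} gives $v(\sigma)\le Ce^{-9t}$ for $\sigma\le1/3$. For
all $\sigma$ we have $v\le C$ and, by \eqref{BE}, $|\nabla v|\le C\sqrt{v/\sigma}$. Hence the
times outside $[t/20,3t]$ contribute $\cO(e^{-3t})$ to both $G\nu$ and $\nabla G\nu$. Thus
\[
G\nu(x)=(1+o(1))\sqrt{\pi t}\,e^{-2t}h(t,x),
\]
which says that $z-\hat z\to0$ uniformly on $\{|z|\le L\}$.

For the gradient, $\nabla G\nu=\int e^{-\sigma}v\nabla\alpha\,\dd\sigma$ and $|\nabla\alpha|\le C$ on
$[t/20,3t]$. So it suffices to show that $\nabla\alpha(\sigma,x)-\nabla\alpha(t,x)\to0$ uniformly
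for $|\sigma-t|\le t^{2/3}$. This difference is $\nabla P_1w(x)$, where
\[
w(y)=\frac{v(\sigma-1,y)}{v(\sigma,x)}-\frac{v(t-1,y)}{v(t,x)} .
\]
By \eqref{Lambda}, $|w(y)|\le e^{C(1+d(x,y))}$, and $z(t,y)$ is bounded on each ball of fixed radius around
$x$. Applying \eqref{scale} at $x$ and at $y$ shows that $w\to0$ uniformly on each such ball. By
\eqref{gauss}, $P_1(w^2)(x)\to0$, and \eqref{BE} gives the claim.

It remains to treat points where $|z(t,x)|>L$. Both $z$ and $\hat z$ decrease in time. If
$z(t,x)>L$, then $z(\cdot,x)$ equals $L$ at a later time, so $\hat z(t,x)\ge L-o(1)$. If
$z(t,x)<-L$ and $z(\cdot,x)$ equals $-L$ somewhere in $[t/2,t]$, then likewise
$\hat z(t,x)\le-L+o(1)$. Otherwise $z(\sigma,x)\le0$ for all $\sigma\ge t/2$. Then
$v(\sigma)\ge e^{-\sigma}$ for those $\sigma$, so $G\nu(x)\ge\frac12e^{-t}$ and
$\hat z\le-t+\cO(\log t)$. Since $L$ is arbitrary, the lemma follows.
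\end{proof}

\end{document}
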